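# On primes represented by shifted binary quadratic forms of large discriminant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a primitive positive definite binary quadratic form of discriminant $D$, and let $a\neq0$. For all $|D|\le X^{1/12}$ we prove, unconditionally, an asymptotic formula for the primes $f(x,y)+a$ up to $X$ counted with multiplicity, and we find the order of magnitude of their number counted without multiplicity. The method also applies to indefinite forms. It gives a Linnik theorem for quadratic polynomials in two variables: the least prime value is at most a fixed power of the height. As a consequence, a circle of curvature $a\ne0$ in a primitive integral Apollonian packing touches a circle of prime curvature at most $(2|a|)^{O(1)}$.

## §0. Introduction

Let $f$ be a primitive positive definite binary quadratic form of discriminant $D$, and let $a\ne0$ be an integer. Write $U_f(X)$ for the number of positive integers $n\le X$ represented by $f$, and $\pi_f(X;a)$ for the number of these with $n+a$ prime. For fixed $f$, Iwaniec [Iw1] showed that $\pi_f(X;a)\asymp X(\log X)^{-3/2}$. We are concerned with the case where $D$ grows with $X$.

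By work of Blomer and Granville [B-G], the behaviour of $U_f$ falls into three ranges.

(i) For $|D|\le(\log X)^{\log2-\varepsilon}$, one has $U_f(X)=X(\log X)^{-1/2+o(1)}$.

(ii) For $(\log X)^{2\log2+\varepsilon}\le|D|\le X$, one has $U_f(X)\asymp X/\sqrt{|D|}$.

(iii) Between these there is a transition.

Motivated by prime curvatures in Apollonian packings, Bourgain and Fuchs [B-F] proved that $\pi_f(X;a)\gg X(\log X)^{-3/2-\varepsilon}$ in range (i). They show that nearly every squarefree shifted prime represented by the genus is represented by $f$ itself. This cannot hold once the class number is much larger than the typical number of ideals of a given norm. We work with the single form throughout and reach a power of $X$.

Let $\varrho(p)$ be the number of zeros of $f+a$ modulo $p$, and put
$$\mathfrak S(f,a)=\prod_p\Big(1-\frac{\varrho(p)}{p^2}\Big)\Big(1-\frac1p\Big)^{-1}.$$
Up to absolute constants, this lies between $1/\log\log 3|aD|$ and $\log\log3|aD|$.

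**Theorem 1.** *For any $A>0$, uniformly for $|D|\le X^{1/12}$ and $0<|a|\le(\log X)^A$,*
$$\sum_{f(x,y)\le X}\Lambda\big(f(x,y)+a\big)=\frac{2\pi X}{\sqrt{|D|}}\Big(\mathfrak S(f,a)+O_A\big((\log X)^{-A}\big)\Big).$$
*In particular, the least prime of the form $f(x,y)+a$ is $O_a(|D|^{12})$.*

At the top of this range, $f$ takes only $O(X^{23/24})$ values up to $X$. The next result treats the three ranges at once, and it contains the lower bound of [B-F].

**Theorem 2.** *Fix $a\neq0$. For $X\ge X_0(a)$, uniformly for $|D|\le X^{1/12}$,*
$$\pi_f(X;a)\asymp_a\mathfrak S(f,a)\,\frac{U_f(X)}{\log X}.$$

Iwaniec [Iw2] proved the analogue of Dirichlet's theorem for quadratic polynomials in two variables. We prove the analogue of Linnik's theorem.

**Theorem 3.** *There is an absolute constant $L_0$ with the following property. Let $P\in\mathbb Z[x,y]$ be an irreducible quadratic polynomial whose coefficients are at most $H_0\ge2$ in absolute value. Suppose that $P$ is unbounded above, has no fixed prime divisor, and is not a polynomial in one linear form. Then $P$ represents a prime $p\le H_0^{L_0}$.*

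**Corollary 4.** *In a primitive integral Apollonian packing, every circle of curvature $a\neq0$ is tangent to a circle of prime curvature at most $(2|a|)^{L_1}$, where $L_1$ is absolute.*

For a fixed form, asymptotic formulas with multiplicity go back to Bredihin and Linnik (see [F-I]). The closest earlier work on Theorem 1 is that of Pitt [Pi] and of Assing, Blomer and Li [A-B-L]. Theorem 1.3 of [A-B-L] saves a power of $X$ for cusp form coefficients at shifted primes, with unspecified polynomial dependence on the conductor. Their Theorem 2.2 treats Eisenstein coefficients of conductor up to a power of $\log X$, and up to an unspecified power of $X$ under GRH. For fixed forms, coprimality and congruence conditions were added to Iwaniec's theorem in [F+]. Recently Jiang, Lau and Lü [J-L-L] found the asymptotic without multiplicity for $x^2+y^2+1$. We do not obtain such an asymptotic in Theorem 2, and the exponent $1/12$ is not expected to be optimal.

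As in [Pi], the sum over primes is reduced to bilinear sums with one variable up to about $X^{1/4}$, and to sums with two smooth variables. The bilinear sums lead to the equation
$$m_2f(z_1)-m_1f(z_2)=a(m_1-m_2).$$
This is a norm equation for a quaternion order of reduced discriminant $|D|m_1m_2$. We count its solutions directly on the unit group of that order. This keeps the dependence on $D$ sharp enough, and it needs no assumption on the sign of $D$ or on common factors of $D,m_1,m_2$.

The counting result is proved in §1. It adapts the kernel argument of Duke, Friedlander and Iwaniec as developed by Grimmelt and Merikoski [G-M]. Its gain against exceptional eigenvalues is of the kind found by Deshouillers and Iwaniec [D-I]. In §2 we deduce that primes do not distinguish the values of the polynomial from a truncated singular series. In §3 we evaluate the latter, treating a possible exceptional zero as in [M-V]. Multiplicities are removed by a weight depending only on small prime ideals, together with a stopping argument in the style of Erdős and Shiu [Sh]. The degenerate cases of Theorem 3 are classical and are reviewed in the Appendix.

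**Notation.** Throughout, $X$ is large, $R=X^\eta$ with $0<\eta\le\eta_0$ fixed, and $2\le H\le R$. Exponents written $O(1)$ are absolute. The absolute constant $\eta_0$ is so small that the finitely many factors $R^{O(1)}$ below are at most $X^{0.001}$. In §§1–2 implied constants may depend on $\eta$. We write $U\lesssim V$ if $U\ll_\varepsilon H^{O(1)}X^\varepsilon V$ for every $\varepsilon>0$. Errors smaller than any prescribed power of $X^{-1}$ are called negligible and are often omitted. A function $V$ is *tame* if it is supported in $R^{-O(1)}\le|t|\le R^{O(1)}$ and $V^{(j)}\ll_jR^{O(j+1)}$.

## §1. A counting result for arithmetic Fuchsian groups

**(1).** Let $G=SL_2(\mathbb R)$ and $\theta=7/64$. A *congruence lattice* is the image in $G$ of a congruence subgroup of the norm one group of an indefinite rational quaternion algebra, which may be split.

We use the Kim–Sarnak bound [K-S] and the Jacquet–Langlands correspondence in the following standard form (see [Ve, §9.1]). If $\Gamma$ is a congruence lattice and $u,v\in L^2(\Gamma\backslash G)$ are orthogonal to the constants, then
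$$\langle g u,v\rangle\ll_\varepsilon\|g\|^{-1+2\theta+\varepsilon}\|u\|_*\|v\|_*, \tag{1.1}$$
uniformly in $\Gamma$. Here $\|u\|_*$ is the sum of the $L^2$ norms of $u$ and of its derivative along $SO(2)$.

Let $\Gamma_1,\Gamma_2$ be congruence lattices, with characters $\chi_1,\chi_2$ whose kernels are congruence lattices. Let $\mathcal M=\Gamma_1\mathcal M\Gamma_2\subset G$, with $d_1=|\Gamma_1\backslash\mathcal M|$ and $d_2=|\mathcal M/\Gamma_2|$ finite. Let $\lambda:\mathcal M\to\mathbb C$ satisfy $|\lambda|\le1$ and
$$\lambda(\gamma_1g\gamma_2)=\chi_1(\gamma_1)\lambda(g)\chi_2(\gamma_2).$$
Put $\rho=\operatorname{vol}(\Gamma_2\backslash G)^{-1}\sum_{\mathcal M/\Gamma_2}\lambda$ if both characters are trivial, and $\rho=0$ otherwise. If $\lambda=1$, then $\rho=d_i/\operatorname{vol}(\Gamma_i\backslash G)$ for both $i$. Define
$$k_F(x,y)=\sum_{g\in\mathcal M}\lambda(g)F(x^{-1}gy).$$

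**Lemma 1.** *Let $F$ be smooth and supported in $\|g\|\le T_0$. Suppose that its mixed left and right invariant derivatives, up to a certain absolute order, are bounded by $1$. For compactly supported complex measures $\mu_1,\mu_2$ on $G$,*
$$\iint\Big(k_F-\rho\int F\Big)d\mu_1d\mu_2\ll_\varepsilon(d_1d_2J_1J_2)^{1/2}\,T_0^{1+2\theta+\varepsilon},$$
*where $J_i=\iint\#\{\gamma\in\Gamma_i:\|x^{-1}\gamma y\|\ll1\}\,d|\mu_i|(x)\,d|\mu_i|(y)$.*

*Proof.* The operator $\mathcal Tu(x)=\sum_{g\in\mathcal M/\Gamma_2}\lambda(g)u(g^{-1}x)$ maps $L^2(\Gamma_2\backslash G,\chi_2)$ to $L^2(\Gamma_1\backslash G,\chi_1)$ and commutes with $G$. By Cauchy's inequality and unfolding, its norm is at most $(d_1d_2)^{1/2}$.

A parametrix for a power of an invariant elliptic operator writes the Dirac mass as $\phi_0+\mathcal D*\phi_1$, with fixed $\phi_0,\phi_1\in C_c^2(G)$ and $\mathcal D$ in the enveloping algebra. Apply this on both sides of $F$. Then $F$ is a sum of four functions
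$$g\mapsto\iint\phi(x)F'(x^{-1}gy)\phi'(y)\,dx\,dy,$$
where $\phi,\phi'\in C_c^2(G)$ are fixed and $F'$ is a derivative of $F$. After folding, each contributes $\int F'(g)\langle g\mathcal Tu_2,u_1\rangle\,dg$ to $\iint k_F\,d\mu_1d\mu_2$, where
$$u_1(x)=\sum_{\gamma\in\Gamma_1}\bar\chi_1(\gamma)\overline{\mu_1*\phi}(\gamma x),\qquad u_2(y)=\sum_{\gamma\in\Gamma_2}\bar\chi_2(\gamma)\,\mu_2*\phi'(\gamma y).$$
Unfolding gives $\|u_i\|_*^2\ll J_i$. The projections to the constants give the term $\rho\int F$. To the rest we apply (1.1), noting that the ball $\|g\|\le t$ has volume $O(t^2)$. ∎

**(2).** On the set $g_{21}\ne0$ we use the coordinates $s_1=g_{11}/g_{21}$, $g_{21}$ and $s_2=g_{22}/g_{21}$. Haar measure is a multiple of $|g_{21}|\,ds_1\,dg_{21}\,ds_2$. Assume that $\mathcal M$ has at most $(Xt)^{O(1)}$ elements of norm at most $t$, as will be clear in both applications.

**Proposition 5.** *Let $1\le K_1,K_2,T\le X^{O(1)}$, with $K_1K_2\le R^{O(1)}T^2$. Let*
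$$F(g)=\psi_1(s_1)V(g_{21}/T)\psi_2(s_2),$$
*where $V$ is tame, $\psi_i$ is supported in $[-2,2]$, and $\psi_i^{(j)}\ll_jX^{O(1)}(K_i/R)^j$. Then, up to a negligible error,*
$$\sum_{g\in\mathcal M}\lambda(g)F(g)-\rho\int F\ll R^{O(1)}(d_1d_2\mathcal N_1\mathcal N_2)^{1/2}\,T\Big(\frac{T^2}{K_1K_2}\Big)^\theta.$$
*Here one may take*
$$\mathcal N_i=\|\psi_i\|_\infty^2\sum_{\gamma\in\Gamma_i,\ \|\gamma\|\ll K_i}\|\gamma\|^{-1}, \tag{2.1}$$
*or, if $\Gamma_i\subset\Gamma_0(n)$,*
$$\mathcal N_i=(1+K_i/n)\|\psi_i\|_2^2. \tag{2.2}$$

*Proof.* Choose $\varphi\in C_c^\infty[-1,1]$ with integral $1$ and with many vanishing moments, their number depending on $\eta$. By Taylor's formula we may replace $\psi_i$ by its convolution with $K_i\varphi(K_i\,\cdot)$. The cost is negligible, and $\int F$ is unchanged.

Put $T_0=T/\sqrt{K_1K_2}$ and $F_0(g)=\varphi(s_1)V(g_{21}/T_0)\varphi(s_2)$. This function is supported in $\|g\|\le R^{O(1)}T_0$. Invariant vector fields are linear in the matrix entries, so its invariant derivatives of bounded order are $\ll R^{O(1)}$. Let
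$$x(s,K)=\begin{pmatrix}1&s\\0&1\end{pmatrix}\begin{pmatrix}K^{-1/2}&0\\0&K^{1/2}\end{pmatrix}.$$
The coordinates of $x(s,K_1)^{-1}g\,x(-s',K_2)$ are $K_1(s_1-s)$, $g_{21}/\sqrt{K_1K_2}$ and $K_2(s_2-s')$. Hence the sum to be estimated is
$$\iint k_{F_0}\big(x(s,K_1),x(-s',K_2)\big)\,K_1\psi_1(s)\,ds\;K_2\psi_2(s')\,ds'.$$

By Lemma 1 it suffices to show that $J_i\ll K_i\mathcal N_i$. The two cases are alike, so drop the index. If $|s|,|s'|\le2$ and $\|x(s,K)^{-1}\gamma x(s',K)\|\ll1$, then
$$\gamma_{21}\ll K,\qquad\gamma_{11}-s\gamma_{21}\ll1,\qquad\|\gamma\|\ll1+|\gamma_{21}|. \tag{2.3}$$
Given $\gamma$ and $s$, the variable $s'$ is confined to an interval of length $O(1/K)$. By symmetry and $2|\psi(s)\psi(s')|\le|\psi(s)|^2+|\psi(s')|^2$,
$$J\ll K\int|\psi(s)|^2\,\#\{\gamma\text{ satisfying (2.3)}\}\,ds.$$
A given $\gamma$ satisfies (2.3) on a set of $s$ of measure $O(1/\|\gamma\|)$, which gives (2.1). In $\Gamma_0(n)$, for fixed $s$, each value of $\gamma_{21}$ allows $O(1)$ matrices, which gives (2.2). ∎

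## §2. Application to the values of a quadratic polynomial

**(3).** Let $D$ be a nonsquare discriminant of either sign, and put
$$\Delta=|D|\le X^{1/12},\qquad Y=X/\sqrt\Delta.$$
Let $\mathcal O$ be the order of discriminant $D$ in $\mathcal K=\mathbb Q(\sqrt D)$. Up to sign, every primitive form of discriminant $D$ is $f(z)=N(z)/N\mathfrak a$ on an invertible $\mathcal O$-ideal $\mathfrak a$.

For $u\in\mathcal K_\infty=\mathcal K\otimes\mathbb R$, let $|u|^2$ be the mean of the squared moduli of its two conjugates. Put $\tilde z=z/\sqrt{N\mathfrak a}$. The lattice $\tilde{\mathfrak a}$ has covolume $\asymp\sqrt\Delta$, and its nonzero vectors have length at least $1$. Thus
$$\#\{z\in\mathfrak a:0<|\tilde z|\le t\}\ll t+t^2/\sqrt\Delta. \tag{3.1}$$
Counting ideals and units shows that $f$ takes each value $O(X^\varepsilon)$ times on $|\tilde z|\le X^{O(1)}$.

Let $a,b,\kappa$ be integers with $0<|a|,b,|\kappa|\le H$, and consider
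$$Q(z)=(f(z)+a)/\kappa,\qquad z\in\Omega=z_0+b\mathfrak a\subset\mathfrak a.$$
We assume that $Q(z_0+bz)$ has integer coefficients in a basis of $\mathfrak a$.

Let $W$ be a real smooth function on $\mathcal K_\infty$, supported where $|u|\le2$ and $\operatorname{sgn}(\kappa)N(u)\ge1/H$, with derivatives of order $j$ bounded by $O_j(H^j)$. Put $W_X(z)=W(\tilde z/\sqrt X)$. Define $w$ by
$$\int w(t)\phi(t)\,dt=\int W_X(z)\phi(Q(z))\,dz,$$
where $dz$ gives $b\mathfrak a$ covolume $1$. Then $w$ is supported in $[X/2H^2,5X]$, and $w^{(j)}\ll_j\Delta^{-1/2}H^{O(j+1)}X^{-j}$.

The symbols $\mathbb E,\mathbb P$ refer to Haar probability measure on profinite completions. For $\alpha\in\mathbb Q/\mathbb Z$ with denominator $\operatorname{den}\alpha$, put
$$\mathcal G(\alpha)=\mathbb E_{z\in\hat\Omega}\,e(\alpha Q(z)),\qquad\sigma_q(n)=\sum_{\operatorname{den}\alpha=q}\mathcal G(\alpha)e(-\alpha n).$$
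We shall compare the sequences
$$\mathcal A(n)=\sum_{z\in\Omega,\ Q(z)=n}W_X(z),\qquad\mathcal B(n)=w(n)\sum_{q\le R}\sigma_q(n),$$
and we write $\mathcal E=\mathcal A-\mathcal B$.

One consequence of Poisson summation is used repeatedly. Take a compactly supported weight that is smooth in $\tilde z$ on the scale $\sqrt X/R^{O(1)}$, and a function of period at most $X^{0.4}$. The sum of their product over $\mathfrak a$ is the integral of the first times the mean of the second, up to a negligible error. This is because nonzero vectors dual to $\tilde{\mathfrak a}$ have length $\gg\Delta^{-1/2}$.

**(4).** For a primitive character $\chi$ modulo $r$, and for positive integers $m_1,m_2$, put
$$c_q(\chi)=\mathbb E_{n\in\hat{\mathbb Z}^\times}\chi(n)\sigma_q(n),\qquad\Sigma(q_1,q_2)=\mathbb E_{n\in\hat{\mathbb Z}}\,\sigma_{q_1}(m_1n)\sigma_{q_2}(m_2n).$$
Note that $c_q(\chi)=0$ unless $r\mid q$.

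**Lemma 2.** *We have*
$$\sigma_q(0)\ll|ab\kappa|^{O(1)}(q,D)^{1/2}q^{-1/2+\varepsilon},\qquad c_q(\chi)\ll|ab\kappa|^{O(1)}(q,D)^{1/2}r^{1/2}q^{-3/2+\varepsilon}. \tag{4.1}$$
*For $1\le L\le M\le X$ and $Z\ge1$,*
$$\sum_{\substack{m_1,m_2\asymp M\\0<|m_1-m_2|\le L}}\ \sum_{q_1\ge Z}\ \sum_{q_2}|\Sigma(q_1,q_2)|\lesssim MLZ^{-1/8}. \tag{4.2}$$

*Proof.* Since $f$ is primitive, squaring and differencing gives $\mathcal G(\alpha)\ll b^2(q,D)^{1/2}/q$ when $\operatorname{den}\alpha=q$.

Let $t$ run over the units of $\hat{\mathbb Z}$ congruent to $1$ modulo $b\kappa$. The substitution $z\mapsto tz$ gives
$$\mathcal G(t^2\alpha)=\mathcal G(\alpha)\,e\big(\alpha a(t^2-1)/\kappa\big).$$
For any Dirichlet character $\psi$,
$$\mathbb E_t\,\psi(t)\,e\big(\alpha a(t^2-1)/\kappa\big)\ll|ab\kappa|^{O(1)}(\operatorname{den}\alpha)^{-1/2+\varepsilon}. \tag{4.3}$$
To see this, detect the congruence on $t$ by characters, and expand the exponential in multiplicative characters using Gauss sums. Only characters with a prescribed square survive.

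Now average over $\alpha\mapsto t^2\alpha$ in the sums defining $\sigma_q(0)$ and $c_q(\chi)$. This gives (4.1), on using $|\mathbb E_{n\in\hat{\mathbb Z}^\times}\chi(n)e(-\alpha n)|\le\sqrt r/\varphi(q)$ for the second bound.

Next, $\Sigma(q_1,q_2)$ is the sum of $\mathcal G(\alpha_1)\overline{\mathcal G(\alpha_2)}$ over $\operatorname{den}\alpha_i=q_i$ with $m_1\alpha_1=m_2\alpha_2$. If there are any such pairs, then $q_i=u_iq_0$ with $u_i=(q_i,m_i)$, and there are at most $q_0u_1u_2$ of them. Put $h=m_1-m_2$. Since $h\alpha_1=-m_2(\alpha_1-\alpha_2)$, we have
$$\operatorname{den}(\alpha_1-\alpha_2)\ge\frac{q_1}{(q_1,h)}\ge\frac{q_1}{(q_0,h)(m_1,h)}.$$
Average over $t$ and use (4.3) with exponent $1/4$. For $q_1\ge Z$ this gives
$$\Sigma(q_1,q_2)\ll H^{O(1)}Z^{-1/8}\big((m_1,D)+(m_2,D)\big)\frac{(q_0,D)}{q_0^{9/8}}(q_0,h)^{1/4}(m_1,h)^{1/4}.$$
There are $\lesssim1$ choices of $u_1,u_2$, and $(m_1,h)=(m_2,h)$. In the term containing $(m_i,D)$, sum first over $h$ by Cauchy's inequality, then over $m_i$ and $q_0$. This gives (4.2). ∎

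**(5).** We turn to the bilinear sums.

**Lemma 3.** *If $X^{0.045}\le M\le X^{0.251}$ and $|\alpha_m|,|\beta_n|\le1$, then*
$$S:=\sum_{m\asymp M}\sum_n\alpha_m\beta_n\mathcal E(mn)\lesssim YR^{-1/16}.$$

*Proof.* Cut the range of $m$ into intervals of length $L=X^{0.045}$. Cauchy's inequality over $n$ and over the intervals gives
$$|S|^2\ll\frac XL\sum_{|m_1-m_2|\le L}\Big|\sum_n\mathcal E(m_1n)\mathcal E(m_2n)\Big|. \tag{5.1}$$
Since $\sum_n\mathcal E(n)^2\ll R^{O(1)}Y$, the diagonal contributes $\ll R^{O(1)}XY/L\le R^{O(1)}Y^2X^{-0.003}$.

Let $h=m_1-m_2\ne0$. By symmetry we may assume $ah>0$. Put
$$\mathfrak I=\int w(m_1t)w(m_2t)\,dt\lesssim\frac X{M\Delta},\qquad\Sigma=\sum_{q_1,q_2}\Sigma(q_1,q_2).$$
We claim that
$$\sum_n\mathcal A(m_1n)\mathcal A(m_2n)=\Sigma\cdot\Big(\mathfrak I+O\Big(R^{O(1)}X^{-0.004}\frac X{M\Delta}\Big)\Big). \tag{5.2}$$
By Poisson summation, each of the three corresponding sums involving $\mathcal B$ equals $\mathfrak I\sum\Sigma(q_1,q_2)$, with the restriction $q_i\le R$ wherever $\mathcal B$ occurs. So the main terms in (5.1) combine to $\mathfrak I\sum_{q_1,q_2>R}\Sigma(q_1,q_2)$. The lemma then follows from (4.2), used with $Z=R$ and with $Z=1$.

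The left side of (5.2) counts, with weights, the pairs $z_1,z_2\in\Omega$ such that
$$m_1\mid Q(z_1),\qquad m_2f(z_1)-m_1f(z_2)=ah. \tag{5.3}$$
Let $B=\mathcal K+\mathcal Kj$, where $j^2=m_1m_2$ and $ju=\bar uj$. The equation in (5.3) says that $\xi=m_2z_1+z_2j$ has reduced norm $ahm_2N\mathfrak a$.

Write $M_2(\mathbb R)=\mathcal K_\infty+\mathcal K_\infty J$ with $J^2=1$ and $\|u+vJ\|\asymp|u|+|v|$, and put $j=\sqrt{m_1m_2}\,J$. Let $\mathcal M\subset G$ consist of the normalized solutions
$$g=\xi/\sqrt{\operatorname{nrd}\xi}=(\sqrt{m_2}\,\tilde z_1+\sqrt{m_1}\,\tilde z_2J)/\sqrt{ah}. \tag{5.4}$$
Put $F(g)=W_X(z_1)W_X(z_2)$ and $\lambda=1$.

*The groups.* Consider the orders $\mathcal O_1=\mathcal O+\mathfrak a\bar{\mathfrak a}^{-1}j$ and $\mathcal O_2=\mathcal O+\mathcal Oj$. Let $\Gamma_i$ be the group of norm one elements of $1+b\kappa\mathcal O_i$. Left and right multiplication of $\xi$ by $u+vj$ send $(z_1,z_2)$ respectively to
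$$(uz_1+m_1v\bar z_2,\ uz_2+m_2v\bar z_1),\qquad(uz_1+m_1\bar vz_2,\ \bar uz_2+m_2vz_1).$$
As $N(u)=1+m_1m_2N(v)$, all the conditions on $z_1,z_2$ are preserved. Hence $\Gamma_1\mathcal M\Gamma_2=\mathcal M$.

Both orders have reduced discriminant $\Delta m_1m_2$. The norm one group of a maximal order has covolume $O(\operatorname{disc}B)$ [Vo, Ch. 39]. Passing to a suborder of index $n$ multiplies the covolume by at most the index of the profinite unit groups, which is $O(n^{1+\varepsilon})$. Therefore $\operatorname{vol}(\Gamma_i\backslash G)\lesssim\Delta M^2$.

To count the elements $u+vj$ of $\Gamma_i$, choose $v$ by (3.1), and then choose $u$, whose norm is determined. This gives
$$\#\{\gamma\in\Gamma_i:\|\gamma\|\le t\}\lesssim1+\frac tM+\frac{t^2}{M^2\sqrt\Delta}\qquad(t\le X). \tag{5.5}$$

*The main term.* The quadric (5.3) is a principal homogeneous space for the norm one group of $B$. It has a rational point by the Hasse–Schilling theorem, and the group has strong approximation and Tamagawa number $1$. So Siegel's mass formula applies (see [B-R]). It states that $\rho\,dg$ is the real measure attached to the form
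$$dz_1\,dz_2\big/d\big(m_2Q(z_1)-m_1Q(z_2)\big),$$
multiplied by the volumes of the sets of $p$-adic solutions for the same form.

The real integral of $F$ is $\mathfrak I$. The distribution of $Q$ on $\mathbb Z_p$ has the $L^2$ density $\sum_i\sigma_{p^i}$, so the $p$-adic volume is $\sum_{i,i'}\Sigma(p^i,p^{i'})$. Thus $\rho\int F=\Sigma\,\mathfrak I$. The change of variables (5.4) shows also that $\rho\lesssim\Sigma|h|/(\Delta M^2)$. Hence
$$d_1,d_2\lesssim\Sigma\,|h|.$$

*The error.* Put $T=(MX/ah)^{1/2}$. On the support of $F$ we have $T/H\ll\|g\|\ll T$. By a partition of unity, and multiplication by rotations through $\pi/2$ on either side, we may assume that $|s_1|,|s_2|\le3/2$ and $|g_{21}|\asymp\|g\|$. Fourier expansion in $s_1,s_2$ then writes $F$ as a sum of $R^{O(1)}$ functions as in Proposition 5, with $\|\psi_i\|_\infty\ll1$ and
$$K_1=K_2=M^2\sqrt\Delta.$$
We have $K_1K_2\le T^2$, and $\mathcal N_i\lesssim1$ by (2.1) and (5.5). The error is therefore
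$$\ll R^{O(1)}\Sigma\,|h|\Big(\frac{MX}{|h|}\Big)^{1/2}\Big(\frac X{|h|M^3\Delta}\Big)^\theta=R^{O(1)}\Sigma\,\frac X{M\Delta}\cdot\Delta^{1/2}\Big(\frac{|h|M^3\Delta}X\Big)^{25/64}.$$
Since $\frac1{24}+\frac{25}{64}\big(0.045+0.753+\frac1{12}-1\big)<-0.004$, this proves (5.2). ∎

**(6).** Next we treat sums with two smooth variables.

**Lemma 4.** *Let $1\le M\le N$. Let $V_1,V_2$ be smooth and supported in $[1/2,2]$, with $V_i^{(j)}\ll_j\log X$. Then*
$$\sum_{\ell\le X^{0.364}}\Big|\sum_{m,n}V_1(m/M)V_2(n/N)\mathcal E(\ell mn)\Big|\lesssim YR^{-1/2}.$$

*Proof.* We may assume that $X/H^2\ll\ell MN\ll X$. Then $\ell M^2\ll X$ and $N\ge X^{0.3}$. For $d=\ell m$ put $W_d(z)=W_X(z)V_2(Q(z)/dN)$ and
$$r_d=\sum_{z\in\Omega,\ d\mid Q(z)}W_d(z)-\mathbb P(d\mid Q)\int W_d\,dz.$$
By (4.1), $\mathbb P(d\mid Q)=d^{-1}\sum_{q\mid d}\sigma_q(0)\lesssim1/d$. Poisson summation gives
$$\sum_nV_2(n/N)\mathcal B(dn)=\frac1d\sum_{q\mid d,\ q\le R}\sigma_q(0)\int W_d\,dz.$$
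By (4.1) again, the missing terms $q>R$ contribute $\lesssim YR^{-1/2}$ in total. It remains to estimate $\sum_\ell\big|\sum_mV_1(m/M)r_{\ell m}\big|$.

Write $d=d_0d'$ and $\ell=\ell_0\ell'$, where $d',\ell'$ are the largest divisors prime to $2ab\kappa D$. There are $\lesssim1$ integers up to $X$ composed of primes dividing $2ab\kappa D$. If $d_0>R$, then $d_0$ has a divisor in $(R,X^{1/10}]$. Counting the $z$ for which such a divisor divides $Q(z)$, we see that these $d$ contribute $\lesssim Y/R$.

Now fix $\ell$ and $d_0\le R$, and put $q=2|a\kappa|bd_0$. The conditions $z\in\Omega$ and $d_0\mid Q(z)$ define a union of classes $z_1$ modulo $q\mathfrak a$. Fix one of these classes.

Identify $\mathfrak a$ with $\mathbb Z^2$, put $\xi^\perp=(\xi_2,-\xi_1)$, and let $\chi_D$ be the Kronecker symbol. Detecting the congruence by additive characters and completing the square, we find
$$\sum_{\substack{z\bmod d'\\f(z)\equiv-a}}e\Big(\frac{\bar q\,\xi\cdot z}{d'}\Big)=\sum_{\substack{tc=d'\\t\mid\xi}}t\,\chi_D(c)\,S\big(a,\overline{Dq^2}f(\xi^\perp/t);c\big),$$
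where $S$ is the Kloosterman sum. Apply Poisson summation modulo $qd'$. The zero frequencies cancel the main term in $r_d$. After fixing $t$ and the reduced class $c_0$ of $c$ modulo $q$, we are left with
$$\frac1{q^2t}\sum_{\substack{c\equiv c_0\ (q)\\\ell_1\mid c}}\frac{\chi_D(c)}{c^2}V_1\Big(\frac cC\Big)\sum_{\xi\ne0}\widehat W_{d_0tc}\Big(\frac\xi{qc}\Big)e\Big(\frac{\bar c_0\,\xi\cdot z_1}q\Big)S\big(a,\overline{Dq^2}f(\xi^\perp);c\big). \tag{6.1}$$
Here $C=\ell M/(d_0t)$ and $\ell_1=\ell'/(\ell',t)$. If the sum is not empty, then
$$1/2\le C/\ell_1\le M,\qquad C^2/\ell_1\ll X.$$

The Fourier transform in (6.1) is negligible unless $|\widetilde{\xi^\perp}|^2\le K:=R^{O(1)}C^2\Delta/X$. For such $\xi$, its product with $V_1(c/C)/Y$ is a tame function of $c/C$. Separate $c$ from $\xi$ by Mellin inversion, and put $r=q^2\Delta$. Then (6.1) is bounded by $R^{O(1)}Y/(tC^2)$ times the modulus of a sum
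$$\mathcal S=\sum_{\substack{c\equiv c_0\ (q)\\\ell_1\mid c}}\chi_D(c)V(c/C)\sum_{0<|k|\le K}\beta_k\,S(a,\bar rk;c).$$
Here $V$ is tame and supported on the positive axis. By (3.1),
$$\|\beta\|_2^2\lesssim\sqrt K+K/\sqrt\Delta. \tag{6.2}$$

Let $\mathcal M$ be the set of matrices
$$g=\frac1{\sqrt r}\begin{pmatrix}ru&y\\rc&rv\end{pmatrix},\qquad u,v,y,c\in\mathbb Z,\quad ruv-cy=1,\quad\ell_1\mid c.$$
This is an Atkin–Lehner coset of $\Gamma_0(r\ell_1)$. Let $\Gamma_1=\Gamma_2$ be the subgroup of $\Gamma_0(r\ell_1)$ with $\gamma_{11}\equiv1\pmod q$, carrying the character $\chi_D(\gamma_{11})$. Put $\lambda(g)=\chi_D(c)1_{c\equiv c_0\,(q)}$. The hypotheses of (1) hold, with $d_1,d_2\le q$.

Take a smooth $\varphi_0$ supported in $[-1,1]$ whose integer translates sum to $1$, and put
$$\psi_1(s)=\varphi_0(s)e(as),\qquad\psi_2(s)=\varphi_0(s)\sum_k\beta_ke(ks).$$
Since $s_1=u/c$ and $s_2=v/c$, the sum $\mathcal S$ is exactly the sum in Proposition 5, with $T=C\sqrt r$. Its main term vanishes because $\int\psi_1=0$. As $K\le R^{O(1)}\ell_1\Delta$, we may take $K_1=R^{O(1)}\ell_1$ and $K_2=R^{O(1)}\ell_1\Delta$. By (2.2),
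$$\mathcal S\ll R^{O(1)}C\sqrt\Delta\,(C/\ell_1)^{2\theta}\|\beta\|_2.$$

If $C\ge\sqrt X$, the second term of (6.2) dominates, and we use $C/\ell_1\le M\ll(X/\ell)^{1/2}$. If $C<\sqrt X$, we use $\|\beta\|_2^2\lesssim K$ and $C/\ell_1\le R(\ell,t)\sqrt X/\ell$. In either case (6.1) is
$$\ll R^{O(1)}\frac{(\ell,t)}t\,X^{1/2+\theta}\big(\Delta^{1/4}\ell^{-\theta}+\Delta^{1/2}\ell^{-2\theta}\big).$$
Summing over $t\le X$, over $d_0,z_1,c_0$, and over $\ell$, we obtain
$$R^{O(1)}YX^{-25/64}\big(\Delta^{3/4}X^{0.364\cdot57/64}+\Delta X^{0.364\cdot50/64}\big)\ll R^{O(1)}YX^{-0.003}.\qquad∎$$

**(7).** Apply Heath-Brown's identity [I-K, Prop. 13.3] to $\sum\Lambda(n)\mathcal E(n)$, with Möbius variables at most $(5X)^{1/4}$. Partition its at most eight variables smoothly into dyadic ranges.

If some product of their sizes lies in $[X^{0.045},X^{0.251}]$, Lemma 3 applies. Otherwise the sizes below $X^{0.045}$ have product $N_0<X^{0.045}$, and the remaining sizes exceed $X^{0.251}$. There are one, two or three of the latter, and they carry smooth coefficients. Take the two largest as $m,n$, with $m=1$ if there is only one. The product $\ell$ of all the other variables is $\ll N_0(X/N_0)^{1/3}\le X^{0.3634}$, so Lemma 4 applies. We have proved the following.

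**Theorem 6.** *In the setting of (3),*
$$\sum_n\Lambda(n)\mathcal A(n)=\sum_n\Lambda(n)\mathcal B(n)+O_\eta\big(H^{O(1)}YR^{-1/20}\big).$$

## §3. Representation of shifted primes

**(8).** We use Gallagher's prime number theorem in the form of [M-V, Lemmas 4.1 and 4.3]. Among primitive characters of conductor at most $R$, at most one has a real zero $\tilde\beta\ge1-c_1/\log R$. If it exists, call it $\tilde\chi$. It is quadratic, its conductor $\tilde r$ satisfies $1-\tilde\beta\gg1/\tilde r$, and we put $\delta=(1-\tilde\beta)\log R$. Otherwise put $\tilde\chi=0$ and $\delta=1$. Then, with absolute constants,
$$\sum_{r\le R}\ \sum_{\chi\bmod r}^{*}\max_I\Big|\sum_{p\in I}^{\#}\chi(p)\log p\Big|\ll\delta e^{-c_2/\eta}X/R.$$
Here $I\subset[1,5X]$ runs over intervals of length at most $5X/R$. The sign $\#$ means that $\sum_{n\in I}1$ is subtracted for $\chi=1$, and that $\sum_{n\in I}n^{\tilde\beta-1}$ is added for $\chi=\tilde\chi$.

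Assume $W\ge0$, and put $\vartheta(\chi)=\sum_pw(p)\chi(p)\log p$. Define $\vartheta^\#$ similarly, using $\int w$ and $\int w(t)t^{\tilde\beta-1}dt$. Partial summation on each interval gives
$$\sum_{r\le R}\ \sum_{\chi\bmod r}^{*}|\vartheta^\#(\chi)|\ll\delta e^{-c_2/\eta}\int w+H^{O(1)}Y/R. \tag{8.1}$$

Let $\nu=\prod_p\nu_p$ be the measure on $\hat\Omega$ given by $d\nu_p=(1-1/p)^{-1}1_{p\nmid Q}\,d\mathbb P$. The mass $|\nu_p|$ is at most $p/(p-1)$, and it is $1+O(p^{-2})$ for $p\nmid2ab\kappa D$. By multiplicativity and (4.1),
$$\sum_qc_q(\chi)=\int\chi(Q)\,d\nu=c_r(\chi)\prod_{p\nmid r}|\nu_p|\ll|ab\kappa|^{O(1)}r^{-1/3}\log\Delta. \tag{8.2}$$
The terms with $q>R$ contribute $\lesssim R^{-1/3}$. Indeed, if $(q,D)=d$, then $[d,r]\mid q$ and $(dr)^{1/2}\le[d,r]$.

Let $\Theta=\sum_i\Theta_i1_{\Omega_i}$, where the $\Omega_i\subset\Omega$ are residue classes to moduli at most $H$ and $\sum|\Theta_i|\le H$. Apply Theorem 6 to each class, expand $\sigma_q(p)$ in characters, and complete the sums over $q$ using (8.1). Higher prime powers contribute only $R^{O(1)}\sqrt X$, here and below. For an absolute $C_0\ge1$ we obtain
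$$\sum_{z\in\Omega}W_X(z)\Theta(z)\Lambda(Q(z))=\sum_{r\le R}\ \sum_{\chi\bmod r}^{*}\vartheta(\bar\chi)\int\Theta\,\chi(Q)\,d\nu+O_\eta(H^{C_0}YR^{-1/20}). \tag{8.3}$$

From now on we take $H=R^{1/(40C_0)}$. By (8.1), the sum (8.3) equals
$$\iint w(t)\,\Theta\,\big(1-\tilde\chi(Q)t^{\tilde\beta-1}\big)\,d\nu\,dt+O\Big(\delta e^{-c_2/\eta}\int w\int|\Theta|\,d\nu\Big)+O_\eta(YR^{-1/40}), \tag{8.4}$$
where the first implied constant is absolute.

**(9). Proof of Theorem 1.** Take $b=\kappa=1$, $\Theta=1$ and $W(u)=\phi(N(u))$. Here $0\le\phi\le1$ is supported in $[1/H,1]$ and equals $1$ on $[2/H,1-1/H]$. There are $2\pi t/\sqrt\Delta+O(1+\sqrt t)$ points with $f\le t$, so the smoothing costs $O(Y\log X/H)$. We have $w(t)=2\pi\Delta^{-1/2}\phi((t-a)/X)$.

In (8.3), treat the conductors $r\le(\log X)^{A'}$ by the Siegel–Walfisz theorem. They contribute
$$2\pi Y\mathfrak S(f,a)+O\big(Y(\log X)^{-A}\big).$$
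By (8.1), $\sum_\chi|\vartheta(\chi)|\ll Y$. So by (8.2) the other conductors contribute $\ll Y|a|^{O(1)}(\log X)^{1-A'/3}$. Taking $A'$ large in terms of $A$ completes the proof. ∎

**(10). Proof of Theorem 2.** Constants may now depend on $a$. Write $\mathfrak S=\mathfrak S(f,a)$. All ideals below are invertible integral $\mathcal O$-ideals.

For $z\in\hat{\mathfrak a}$, let $\mathfrak s_p(z)$ be the $p$-part of $z\mathfrak a^{-1}$, and put $\mathfrak s_{<t}=\prod_{p<t}\mathfrak s_p$. The $\mathfrak s_p$ are independent under $\mathbb P$. If all prime factors of $N\mathfrak s$ are below $t$, then
$$\mathfrak s_{<t}(z)=\mathfrak s\iff z\in\mathfrak s\mathfrak a\ \text{ and }\ f(z)/N\mathfrak s\text{ has no prime factor below }t. \tag{10.1}$$
The form $f/N\mathfrak s$ is primitive on $\mathfrak s\mathfrak a$. Every primitive form satisfies
$$\mathbb P(p\mid f)\le3/4,\qquad\mathbb P(p^j\mid f)\le2p^{-\lceil j/2\rceil}. \tag{10.2}$$

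Let $1/\omega(\mathfrak s)$ be the number of ideals with the same norm and the same class as $\mathfrak s$. Multiplication by an ideal is injective, so
$$\omega(\mathfrak s\mathfrak t)\le\omega(\mathfrak s). \tag{10.3}$$
Put $\omega_t(z)=\omega(\mathfrak s_{<t}(z))$ and $y=\lfloor X^\tau\rfloor$, where $\tau\le1/100$ is a small constant chosen below. Let $\mathcal W=\mathbb E\,\omega_y$. Then $\mathcal W\ge\mathbb P(\mathfrak s_{<y}=1)\gg(\log X)^{-2}$. We shall prove that
$$U_f(X)\asymp Y\mathcal W,\qquad\pi_f(X;a)\asymp\mathfrak SY\mathcal W/\log X. \tag{10.4}$$

If $1\le n\le X$ is represented by $f$, then
$$1\le\sum_{f(z)=n}\omega_y(z)\ll_\tau1, \tag{10.5}$$
where the upper bound requires that $(n,D)$ have no prime factor $p\ge y$. Indeed, write $z\mathfrak a^{-1}=\mathfrak s_{<y}\mathfrak l$. Each $\mathfrak l$ that occurs contributes exactly $|\mathcal O^\times|$ to the sum, and there are $O_\tau(1)$ possible $\mathfrak l$. The excluded $n$ account for only $O_\tau(Y/y)$ points $z$. So it suffices to estimate sums of $\omega_y(z)$.

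*A moment bound.* Deleting the components $\mathfrak s_p$ with $p$ in a set $S$ can only increase $\omega_t$. It increases the mean of $\omega_t$ by a factor at most $\prod_{p\in S}\mathbb P(\mathfrak s_p=1)^{-1}\le4^{|S|}$. Hence, for $1<t'\le t\le y$ and nonnegative functions $\phi_p$ of $\mathfrak s_p$,
$$\mathbb E\,\omega_{t'}\ll\Big(\frac{\log y}{\log t'}\Big)^2\mathcal W,\qquad\mathbb E\Big[\omega_{t'}\prod_{p<t}(1+\phi_p)\Big]\le\mathbb E\,\omega_{t'}\prod_{p<t}(1+4\mathbb E\phi_p).$$
The second inequality follows on expanding the product.

Let $g(\mathfrak s)=\prod_{p\mid N\mathfrak s}(1+4/p)$, and take $1+\phi_p=g(\mathfrak s_p)(N\mathfrak s_p)^{1/(3\log t)}$. By (10.2) and $e^{2/3}<2$, we have $\sum_{p<t}\mathbb E\phi_p\ll1$. Thus for $u\ge0$,
$$\mathbb E\big[\omega_{t'}\,g(\mathfrak s_{<t})\,1_{N\mathfrak s_{<t}\ge t^u}\big]\ll e^{-u/3}\Big(\frac{\log y}{\log t'}\Big)^2\mathcal W. \tag{10.6}$$

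*Upper bounds.* Let $t\le y$ and $N\mathfrak s\le X^{1/20}$. Apply the fundamental lemma of the sieve [I-K, Lemma 6.3] to (10.1), with level $X^{1/20}$ and a smooth majorant. The remainders are negligible by (3), and we get
$$\#\{z:0<f(z)\le X,\ \mathfrak s_{<t}(z)=\mathfrak s\}\ll Y\,\mathbb P(\mathfrak s_{<t}=\mathfrak s).$$
If $f(z)+a$ is also required to be a prime exceeding $y$, we sift it by the primes $p<y$ not dividing $6aN\mathfrak s$. For these $p$, the events $p\mid f$ and $p\mid f+a$ are disjoint. So the bound is multiplied by $O(\mathfrak Sg(\mathfrak s)/\log y)$.

By (10.2), only $O(YyX^{-1/80})$ points have $N\mathfrak s_p>X^{1/40}$ for some $p<y$. Discard them. Let $t(z)$ be the least integer $t\le y$ with $N\mathfrak s_{<t}>X^{1/40}$, or $y$ if there is none. For the remaining points, $N\mathfrak s_{<t(z)}\le X^{1/20}$. Moreover, $\mathfrak s_{<t}$ determines whether $t(z)=t$.

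Since $\omega_y\le\omega_{t(z)}$, both upper bounds in (10.4) now follow from
$$\mathbb E\big[\omega_{t(z)}\,g(\mathfrak s_{<t(z)})\big]\ll\mathcal W.$$
To prove this, put $y_j=y^{2^{-j}}$ and consider the event $y_{j+1}<t(z)\le y_j$. Apply (10.6) with $t'=y_{j+1}$ and $t=y_j$, taking $u=0$ for $j=0$ and $u=2^j$ otherwise. The event contributes $\ll4^je^{-2^j/3}\mathcal W$, and these bounds are summable.

*Lower bounds.* Put $\omega^*=\omega_y1_{N\mathfrak s_{<y}<y^u}$. It is still monotone in the sense of (10.3). By (10.6), $\mathbb E\,\omega^*\ge\mathcal W/2$ if $u$ is a large absolute constant.

Let $b$ be the product of those primes $p\le3$ that do not divide $a$. We use the points $bz\in\Omega=b\mathfrak a$, so that $Q=b^2f(z)+a$, and we regard $\nu$ as a measure in $z$. Its mass is $\asymp\mathfrak S$, and its factors compare with $\mathbb P$ as follows.

- For $p\mid b$, the measure $\nu_p$ is a multiple of $\mathbb P$.
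- For $p\mid a$, it is supported where $\mathfrak s_p=1$, and there $\omega^*$ is largest.
- For $p\nmid6a$, the $\nu_p$-mass of each value of $\mathfrak s_p$ is at least $(1-4/(p-2)^2)|\nu_p|$ times its probability.

Hence $\int\omega^*d\nu\gg\mathfrak S\mathcal W$.

Let $\lambda_d^-$ be lower bound sieve weights of level $y^u$ for the primes below $y$. Put
$$\Theta(z)=\sum_{\mathfrak s}\omega(\mathfrak s)1_{\mathfrak s\mathfrak a}(z)\sum_{d\mid f(z)/N\mathfrak s}\lambda_d^-,$$
where $\mathfrak s$ runs over the possible values of $\mathfrak s_{<y}$ of norm below $y^u$. Then $\Theta\le\omega^*$. Under $\nu$ conditioned on $z\in\mathfrak s\mathfrak a$, the events $p\mid f(z)/N\mathfrak s$ are independent, with probabilities at most $\min(3/4,4/p)$. So for $u$ large, the fundamental lemma gives
$$\int(\omega^*-\Theta)\,d\nu\le\tfrac1{10}\int\omega^*d\nu. \tag{10.7}$$
The same holds with $\mathbb P$ in place of $\nu$.

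Fix $\eta$ so small that the first error in (8.4) is at most $\frac1{10}\int w\int\omega^*d\nu$. The function $\Theta$ is a bounded linear combination of $y^{O(u)}$ classes to moduli $y^{O(u)}$. We fix $\tau$ so small that it is admissible in (8).

It remains to bound the exceptional term, if there is one. Since $\tilde r\gg\log R$, the largest prime factor $p$ of $\tilde r$ tends to infinity with $X$. By (4.1), $\int\big(\frac Qp\big)d\nu_p\ll p^{-1/3}$. As a function of the $p$-adic coordinate of $z$, the weight $\omega^*$ is constant and maximal outside the set $p\mid f$, which has mass $O(1/p)$. Therefore
$$\int\omega^*\tilde\chi(Q)\,d\nu=o\Big(\int\omega^*d\nu\Big).$$

Taking a fixed nonzero $W\ge0$ supported in $N(u)\le1$, we conclude from (8.4) and (10.7) that
$$\sum_{0<f(bz)\le X}\omega_y(z)\Lambda(f(bz)+a)\gg\mathfrak SY\mathcal W.$$
Summing $W_X\Theta$ over $\mathfrak a$ by Poisson's formula gives similarly $\sum_{0<f(z)\le X}\omega_y(z)\gg Y\mathcal W$. With (10.5), these are the lower bounds in (10.4). ∎

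**(11). Proofs of Theorem 3 and Corollary 4.** Write the quadratic part of $P$ as $cf$, with $f$ primitive of discriminant $D$. The case of square $D$ is in the Appendix. Otherwise, choose the sign of $c$ so that $f$ has positive leading coefficient, and realize $f$ on an integral ideal $\mathfrak a\cong\mathbb Z^2$ of that norm.

Complete the square as $P(\mathbf x)=cf(\mathbf x+\mathbf x_0)+a_0$, and put
$$b=|cD|,\qquad z=b(\mathbf x+\mathbf x_0),\qquad\kappa=cD^2,\qquad a=\kappa a_0.$$
Then $P(\mathbf x)=Q(z)$ as in (3), and $a,b,\kappa,D$ are integers of size at most $H_0^{O(1)}$. The case $a=0$ is also in the Appendix, so assume $a\ne0$. Since $P$ is unbounded above, we can take for $W\ge0$ a fixed bump function supported where $\operatorname{sgn}(\kappa)N(u)\ge1/2$. Put $X=H_0^{L_0}/5$.

We treat two cases together. In the first, $\Theta^*=1$. In the second, $\Theta^*$ is the indicator function of primitive vectors $\mathbf x$, and we assume that no prime divides all the values of $P$ at such vectors. The local factors of $\mathfrak S^*=\int\Theta^*d\nu$ are positive and at least $1-O(1/p)$. They are $1+O(p^{-2})$ for $p\nmid2ab\kappa D$. Hence $\mathfrak S^*\ge H_0^{-O(1)}$.

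In the second case we apply (8.4) to
$$\Theta=\sum_{d\mid\mathbf x,\ d\le\sqrt H}\mu(d).$$
Replacing $\Theta$ by $\Theta^*$ changes each side by $O(H_0^{O(1)}X\log X/\sqrt H)$. So in both cases (8.4) holds for $\Theta^*$, with a final error $O_\eta(H_0^{O(1)}X^{-\eta'}X)$, where $\eta'>0$ depends only on $\eta$.

Möbius inversion and (8.2) give
$$\int\Theta^*\tilde\chi(Q)\,d\nu\ll H_0^{O(1)}\sum_d\min\big(d^{-3/2},\ d^{O(1)}\tilde r^{-1/3}\big)\ll H_0^{O(1)}\tilde r^{-c_3}$$
with $c_3>0$ absolute. There are thus two possibilities.

- This integral is at most $\mathfrak S^*/2$ in absolute value. Then the main term of (8.4) is at least $\frac12\mathfrak S^*\int w$.
- We have $\tilde r\le H_0^{O(1)}$, and so $\delta\ge H_0^{-O(1)}$. Then the main term is at least $\mathfrak S^*\int w(t)(1-t^{\tilde\beta-1})\,dt\gg\delta\,\mathfrak S^*\int w$.

For a small absolute $\eta$, the first error in (8.4) is in either case at most half the main term. The sum is therefore at least
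$$H_0^{-O(1)}X-O(H_0^{O(1)}X^{1-\eta'}).$$
If $L_0$ is large, this exceeds the contribution of higher prime powers, and $P$ takes a prime value at most $5X$. This proves Theorem 3.

For Corollary 4 we use Sarnak's observation [Sa]. The curvatures of the circles tangent to a circle of curvature $a$ are the values of $f_a(x,y)-a$ at coprime pairs, where $f_a$ is a positive definite integral form of discriminant $-4a^2$. We may take $f_a$ reduced, so that its coefficients are $O(a^2)$.

These values include the other three members of a Descartes quadruple containing $a$. A prime dividing all three would divide $a$, by Descartes' relation, contrary to the primitivity of the packing. So the second case above applies. ∎

## Appendix

We prove Theorem 3 in the two cases left aside in (11).

**The discriminant $D$ is a square, possibly zero.** A unimodular substitution of height $H_0^{O(1)}$ gives $P=l(y)x+m(y)$. The hypotheses imply that $l\ne0$ and that $l,m$ are coprime in $\mathbb Q[y]$. So the ideal $(l,m)$ of $\mathbb Z[y]$ contains a positive integer $n\le H_0^{O(1)}$.

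For each $p\mid n$ there is a class $y\bmod p$ at which $l$ and $m$ do not both vanish, since $P$ has no fixed prime divisor. Hence some $|y|\le2n$ has $l(y)\ne0$ and $(l(y),m(y))=1$. Linnik's theorem applies to the resulting progression.

**The discriminant is not a square, and $a=0$.** We use the theorem of Fogels and Weiss [We]. In a quadratic field of discriminant $d$, every narrow ray class modulo an integer $n$ contains a degree one prime of norm at most $(|d|n)^{O(1)}$.

Take $n=b|\kappa|\Delta N\mathfrak a$, so that $n\mathcal O_{\mathcal K}\subset b\mathfrak a$. Choose $z_1\in\Omega$ with $Q(z_1)$ positive and prime to $n$. The part $\mathfrak b$ of $z_1\mathcal O_{\mathcal K}$ prime to $n$ has norm $Q(z_1)$. There is a degree one prime $\mathfrak p=\gamma\mathfrak b$ of norm at most $H_0^{O(1)}$, with $\gamma\equiv1\bmod^{\times}n$ and $N(\gamma)>0$. Then $\gamma z_1\equiv z_1\pmod{n\mathcal O_{\mathcal K}}$. So $\gamma z_1\in\Omega$, and $Q(\gamma z_1)=N\mathfrak p$ is the required prime. ∎
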